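\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ua}{\underline{\mathbf{a}}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\re}{\operatorname{Re}}

\title[The optimal spectral gap]{The optimal spectral gap for suspension semi-flows of angle-multiplying maps:\\ stability and analytic ceiling functions}
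\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the suspension semi-flow of an angle-multiplying map with a generic $C^r$ ceiling function, Tsujii bounded the essential spectral radius of the time-$t$ Perron-Frobenius operator by $\lambda_{\min}^{-t/2}$, where $\lambda_{\min}$ is the minimum expansion rate. We replace $\lambda_{\min}^{-1/2}$ by the smaller, conjectured value $\mu$, given by half a topological pressure, and show that this bound is stable. It holds, with no loss in the exponent, on a $C^r$-dense set of ceiling functions that is open under perturbations with finitely many more derivatives. It also holds for almost every real-analytic ceiling function. Up to an error that tends to zero with the degree, it holds for trigonometric polynomials outside a set of large Hausdorff codimension. For almost every ceiling function, analytic or not, no Banach space between the smooth functions and $L^2$ gives a smaller radius.
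\end{abstract}
\maketitle

\section{Introduction}

The correlations of a chaotic flow are best described by an expansion in finitely many resonances, whose remainder is governed by the essential spectral radius of the transfer operators. Suspension semi-flows of angle-multiplying maps are among the simplest systems for which this radius is hard to find. For them Pollicott \cite{Po} proved exponential decay of correlations. Tsujii \cite{T1} then showed that, for a $C^r$ generic ceiling function with $r\ge3$, the time-$t$ operator on an anisotropic Sobolev space has essential spectral radius at most $\lambda_{\min}^{-t/2}$. A smaller value, given by half a topological pressure, is expected for typical systems. This is a conjecture of Faure and Weich \cite{FW}, which goes back to Dolgopyat and Pollicott \cite{DP}.

The obstacle is one of time scales. At frequency $b$ in the flow direction, the conjectured value corresponds to square-root cancellation among the inverse branches up to arbitrarily large multiples of the Ehrenfest time, which is of order $\log b$. Transversality, as used in \cite{T1} and in its $L^{2p}$ refinement \cite{T2}, works up to one Ehrenfest time, and Faure and Weich reach two for open maps. In other directions, Gossart \cite{Go} used Gaussian perturbations of the ceiling function to decouple the phases in flat traces below the Ehrenfest time. Naud \cite{N} gave lower bounds in terms of the same pressure for circle extensions by random trigonometric polynomials, and Moy \cite{Mo} obtained the conjectured gap at bounded frequencies on random covers of Anosov surfaces.

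In this paper we prove the conjectured bound with two aims in mind. The first is to keep a form of the \emph{openness} in Tsujii's theorem: the bound should survive all sufficiently smooth perturbations, and not only almost all. The second is to reach \emph{rigid} classes of ceiling functions, such as analytic functions and trigonometric polynomials, where one cannot perturb on small scales.

Let $\ell\ge2$ be an integer and let $\tau(x)=\ell x$ on $S^1=\R/\Z$. Write $C^r_+(S^1)$ for the set of positive $C^r$ functions. For an integer $\Lambda\ge2$, let $C^1_+(S^1;\Lambda)$ be the set of $C^1$ functions with $\Lambda^{-1}<f<\Lambda$ and $|f'|<\Lambda$. For $f\in C^1_+(S^1)$, the suspension semi-flow $\bT_f=\{T^t_f\}_{t\ge0}$ on
\[
X_f=\{(x,s)\in S^1\times\R\mid 0\le s<f(x)\}
\]
increases $s$ at unit speed, with $(x,f(x))$ identified with $(\tau(x),0)$. Lebesgue measure is invariant and ergodic. Let $E(w,t)$ be the Jacobian of $T^t_f$ at $w$, which is a power of $\ell$. The minimum expansion rate and the Perron-Frobenius operators are
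\[
\lambda_{\min}(\bT_f)=\lim_{t\to\infty}\min_wE(w,t)^{1/t},\qquad
\cP^t_f\psi(w')=\sum_{T^t_f(w)=w'}\frac{\psi(w)}{E(w,t)}.
\]
The operators $\cP^t_f$ form a strongly continuous semigroup of contractions of $L^2(X_f)$. Let $\Lip(X_f)$ be the space of Lipschitz functions on $X_f$ whose boundary values satisfy $\psi(x,0)=\ell^{-1}\sum_{\tau(y)=x}\psi(y,f(y))$. It contains the $C^1$ functions supported in the interior.

Let $\Pr(\cdot)$ denote topological pressure for $\tau$ (see \cite{PP}). The function
\[
\rho_f(\sigma)=\ell^{-1}\exp\big(\tfrac12\Pr(-2\sigma f)\big),\qquad\sigma\in\R,
\]
is strictly decreasing. For $\epsilon\ge0$ we define $\mu_\epsilon(f)$ by
\[
\rho_f(\log\mu_\epsilon(f))=\ell^{-\epsilon},\qquad\text{and put}\quad\mu(f)=\mu_0(f).
\]
Then $\mu_\epsilon(f)$ is continuous and increasing in $\epsilon$, and $\mu_{1/2}(f)=1$. The number $\mu(f)$ is the conjectured value. If $\nu$ is the equilibrium state of $-2f\log\mu(f)$ and $h(\nu)$ is its entropy, then
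\[
-2\log\mu(f)=\frac{2\log\ell-h(\nu)}{\int f\,d\nu}\ge\frac{\log\ell}{\int f\,d\nu}\ge\log\lambda_{\min}(\bT_f).
\]
Equality forces $\nu$ to be the measure of maximal entropy. Hence
\[
\mu(f)<\lambda_{\min}(\bT_f)^{-1/2}\quad\text{unless $f$ is cohomologous to a constant.}
\]

To state the results we introduce a quantity that counts the Ehrenfest times over which square-root cancellation lasts. For $z=\sigma+ib\in\mathbb{C}$ and $k\in\Z$ put
\[
\cL_{z,f}u(x)=\frac1\ell\sum_{\tau(y)=x}e^{-zf(y)}u(y),\qquad e_k(x)=e^{2\pi ikx}.
\]
Let $\bK(f)\le\infty$ be the supremum of the integers $K\ge0$ such that, for all large $b>0$,
\begin{equation}\label{eq:K}
\|\cL^n_{\sigma+ib,f}e_k\|_\infty\le b^{1/4}\rho_f(\sigma)^n
\quad\text{if }\log\mu(f)\le\sigma\le1,\ n\le K\log_\ell b,\ |k|\le b^K.
\end{equation}

\begin{theorem}\label{th:space}
Let $f\in C^1_+(S^1)$ and $3\le\bK(f)\le\infty$. Then $\bT_f$ is weakly mixing, and there is a Hilbert space $W(X_f)$, with continuous inclusions
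\[
\Lip(X_f)\subset W(X_f)\subset L^2(X_f),
\]
on which every $\cP^t_f$, $t>0$, is bounded and has essential spectral radius at most $\mu_{1/\bK(f)}(f)^t$.
\end{theorem}

The next two theorems are the main results. For an integer $r\ge1$ consider
\begin{equation}\label{eq:g}
g(x)=\sum_{k\ge1}k^{-r-2}(\xi_k\cos2\pi kx+\xi'_k\sin2\pi kx),
\end{equation}
where $\xi_k,\xi'_k$ are independent standard Gaussian variables. Note that $\EE\|g\|_{C^r}<\infty$.

\begin{theorem}\label{th:stable}
For each $r$ and $\Lambda$ there is an integer $R>r$ with the following property. For any $f_0\in C^1(S^1)$, almost surely, every $f\in C^1_+(S^1;\Lambda)$ with $f-f_0-g\in C^R(S^1)$ satisfies $\bK(f)=\infty$.
\end{theorem}

Let $\cT_d\cong\R^{2d+1}$ be the space of real trigonometric polynomials of degree at most $d$.

\begin{theorem}\label{th:trig}
There is a constant $C_0=C_0(\ell)$ such that, for all integers $K\ge3$, $\kappa\ge1$ and $d\ge(K\kappa)^{C_0K}$ and for any $f_0\in C^1(S^1)$, the set
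\[
\{p\in\cT_d\mid f_0+p>0,\ \bK(f_0+p)<K\}
\]
has Hausdorff dimension at most $2d+1-\kappa$.
\end{theorem}

In particular, for almost every positive $f\in\cT_d$ the essential spectral radius is at most $\mu_\epsilon(f)^t$ with $\epsilon=O(\log\log d/\log d)$.

We call a subset of $C^1(S^1)$ \emph{negligible} if it is covered by countably many Borel sets, each of which, for some $d$, meets every translate of $\cT_d$ in a Lebesgue null set. By Fubini's theorem, a negligible set has probability zero for every random Fourier series that converges in $C^1$ and whose coefficients are independent and have densities, however fast they decay. Its complement is prevalent, in the sense of \cite{HSY}, in every Fr\'echet space that contains the trigonometric polynomials and embeds in $C^1(S^1)$. Examples are the spaces of functions that extend holomorphically to a given strip or to the whole plane.

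Let us say that $f$ has the \emph{optimal gap} if the conclusion of Theorem \ref{th:space} holds with the bound $\mu(f)^t$.

\begin{corollary}\label{cor}
{\rm(a)} For every $r\ge1$ there is a dense set $\mathcal{R}\subset C^r_+(S^1)$ of functions with the optimal gap that is open in the following sense: for each $f\in\mathcal{R}$ there are $R<\infty$ and $\delta>0$ such that $f+h\in\mathcal{R}$ whenever $\|h\|_{C^R}<\delta$.

{\rm(b)} Almost surely, every positive function in $g+C^\infty(S^1)$ has the optimal gap.

{\rm(c)} The functions in $C^1_+(S^1)$ without the optimal gap form a negligible set.
\end{corollary}

\begin{proof}
Fix $g\in C^r(S^1)$ for which Theorem \ref{th:stable} holds with $f_0=0$ and every $\Lambda$. Let $\mathcal{R}$ be the union over $\Lambda$ of the sets $C^1_+(S^1;\Lambda)\cap(g+C^{R}(S^1))$, where $R=R(r,\Lambda)$. It contains all positive functions in $g+C^\infty(S^1)$, and these are dense. This gives (a) and (b). Since \eqref{eq:K} is a closed condition on $f$ for each $b$, the sets $\{\bK<K\}$ are Borel. So (c) follows from Theorem \ref{th:trig}.
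\end{proof}

Suppose that $f$ has the optimal gap and $\mu'>\mu(f)$. Proposition \ref{pp:exp} below gives finitely many $\zeta_i\in\mathbb{C}$, integers $m_i\ge0$ and bilinear forms $H_i$ such that
\[
\Big|\int\psi\cdot\varphi\circ T^t_f\,dx\,ds-\sum_iH_i(\psi,\varphi)\,t^{m_i}e^{\zeta_it}\Big|\le C\|\psi\|_{\Lip}\|\varphi\|_{L^2}(\mu')^t
\]
for $\psi\in\Lip(X_f)$, $\varphi\in L^2(X_f)$ and $t\ge0$. In \cite{T1} this requires $\mu'>\lambda_{\min}(\bT_f)^{-1/2}$.

The word ``optimal'' is justified by the following theorem, proved in Appendix \ref{sec:lower}.

\begin{theorem}\label{th:lower}
The following holds for all $f\in C^1_+(S^1)$ outside a negligible set. Let $W$ be a Banach space that embeds continuously in $L^2(X_f)$, contains the $C^\infty$ functions supported in the interior of $X_f$, and is preserved by $\cP^t_f$ for all large $t$. Then, for these $t$, the essential spectral radius of $\cP^t_f$ on $W$ is at least $\mu(f)^t$.
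\end{theorem}

Thus the best essential spectral radius is exactly $\mu(f)^t$ for almost every analytic ceiling function, and it is attained on $W(X_f)$.

\begin{remark}
Two natural statements are not proved here. We do not obtain $R=r$ in Corollary \ref{cor}(a), so the corollary does not contain Tsujii's statement about residual sets. Nor do we obtain the exact bound for any given analytic function, or for trigonometric polynomials of a fixed degree. Note also that $W(X_f)$ is defined through the dynamics and is less explicit than the space in \cite{T1}.
\end{remark}

\section{Proof of Theorem \ref{th:space}}

\subsection{Notation}
Let $\A=\{0,\dots,\ell-1\}$. For $\ba=(a_1,\dots,a_n)\in\A^n$ and $x\in[0,1]$ we put, much as in \cite{T1}, $|\ba|=n$, $[\ba]_j=(a_1,\dots,a_j)$ and
\[
\ba(x)=\frac{x+a_1+a_2\ell+\dots+a_n\ell^{n-1}}{\ell^n},\qquad
s(x,\ba;\phi)=\sum_{j=1}^n\phi([\ba]_j(x)).
\]
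For $x\in[0,1)$ the points $\ba(x)$ are the preimages of $x$ under $\tau^n$, and the base $\ell$ expansion of $\ba(x)$ begins with the digits $a_n,a_{n-1},\dots,a_1$. For real $\phi\in C^1(S^1)$,
\begin{equation}\label{eq:dist}
|\partial_xs(x,\ba;\phi)|\le\|\phi'\|_\infty,\qquad
\Big|\log\sum_{\ba\in\A^n}e^{s(x,\ba;\phi)}-n\Pr(\phi)\Big|\le\|\phi'\|_\infty.
\end{equation}
The second bound follows from the first, because $e^{n\Pr(\phi)}$ lies between the minimum and the maximum of the sum over $x$. With $\phi=-\log\ell-\sigma f$ and $w_\ba=e^{s(x,\ba;\phi)}$ we have
\begin{equation}\label{eq:sum}
\cL^n_{z,f}u(x)=\sum_{\ba\in\A^n}w_\ba e^{-ibs(x,\ba;f)}u(\ba(x)),\qquad
\sum_{\ba\in\A^n}w_\ba^2\le C\rho_f(\sigma)^{2n}.
\end{equation}
Note also that $|\log\rho_f(\sigma)-\log\rho_{\tilde f}(\tilde\sigma)|\le\|\sigma f-\tilde\sigma\tilde f\|_\infty$.

In the rest of this section we fix $f$ with $\bK(f)\ge3$ and drop it from the notation. Put $\sigma_\infty=\log\mu_{1/\bK(f)}(f)<0$.

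\subsection{The resolvent}
We let $\cL_z$ act on the Sobolev space $H^1=H^1(S^1)$, with the norms $\|u\|_{(b)}=\|u\|_{L^2}+|b|^{-1}\|u'\|_{L^2}$.

\begin{lemma}\label{lm:res}
The family $(1-\cL_z)^{-1}$ is meromorphic in $\re z>\sigma_\infty$, with principal parts of finite rank and no poles in $\re z>0$. For each $\sigma_0>\sigma_\infty$ we have
\[
\|(1-\cL_{\sigma+ib})^{-1}\|_{(b)}\le C|b|^{3/4}\qquad\text{for $\sigma_0\le\sigma\le1$ and large $|b|$.}
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_f(\sigma)$. By \eqref{eq:sum} and the Schwarz inequality,
\begin{equation}\label{eq:L2}
\|\cL^n_zu\|_{L^2}\le C\ell^{n/2}\rho^n\|u\|_{L^2}.
\end{equation}
Since $(\cL^n_zu)'=\ell^{-n}\cL_z^nu'-z\sum_{j=1}^n\ell^{-j}\cL_z^j(f'\cL_z^{n-j}u)$, it follows that
\begin{equation}\label{eq:LY}
\|(\cL^n_zu)'\|_{L^2}\le C\ell^{-n/2}\rho^n\|u'\|_{L^2}+C|z|\sum_{j=1}^n\ell^{-j/2}\rho^j\|\cL_z^{n-j}u\|_{L^2}.
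\end{equation}
As $H^1\subset L^2$ is compact, Hennion's theorem \cite{He} bounds the essential spectral radius of $\cL_z$ by $\ell^{-1/2}\rho$, which is less than $1$ for $\sigma>\sigma_\infty$. So $1-\cL_z$ is a holomorphic family of Fredholm operators of index $0$. It is injective for $\sigma>0$, where $\|\cL_z\|_{L^2}<1$. The analytic Fredholm theorem gives the first claim.

Choose an integer $3\le K\le\bK(f)$ with $\ell^{1/K}\rho_f(\sigma_0)<1$. By complex conjugation we may assume $b>0$. Let $n\le n_0=\lfloor K\log_\ell b\rfloor$. We have $\sum_k|\hat u(k)|\le Cb^{1/2}\|u\|_{(b)}$, and the modes of $u$ with $|k|>b^K$ have total $L^2$ norm at most $b^{1-K}\|u\|_{(b)}$. Apply \eqref{eq:L2} to these modes and \eqref{eq:K} to the others. This gives $\|\cL_z^nu\|_{L^2}\le Cb^{3/4}\rho^n\|u\|_{(b)}$, and then \eqref{eq:LY} gives $\|\cL_z^n\|_{(b)}\le Cb^{3/4}\rho^n$. In particular $\|\cL_z^{n_0}\|_{(b)}\le(\ell^{1/K}\rho)^{n_0}$ for large $b$. Hence $\|\cL_z^n\|_{(b)}\le Cb^{3/4}(\ell^{1/K}\rho)^n$ for all $n$, and we may sum the Neumann series.
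\end{proof}

We call the poles in Lemma \ref{lm:res} resonances. There are finitely many of them in each half-plane $\re z\ge\sigma_0>\sigma_\infty$.

\subsection{Expansion in resonances}
For functions of $(x,t)$ put
\[
\cM u(x,t)=\frac1\ell\sum_{\tau(y)=x}u(y,t-f(y)).
\]
Given $\psi$ on $X_f$, there is a unique $u$ on $\{t>-f(x)\}$ with $u(x,-s)=\psi(x,s)$ on $X_f$ and $u=\cM u$ for $t>0$. By the definition of $\cP^t$,
\begin{equation}\label{eq:flux}
\cP^t\psi(x,s)=u(x,t-s).
\end{equation}
If $\zeta$ is a resonance and $F$ is an entire function with values in $H^1$, then
\begin{equation}\label{eq:residue}
u(\cdot,t)=\operatorname{Res}_{z=\zeta}\,e^{zt}(1-\cL_z)^{-1}F(z)
\end{equation}
satisfies $u=\cM u$ for all $t$. Let $E_\zeta\subset L^2(X_f)$ be the finite-dimensional space of the functions $u(x,-s)$ so obtained. By \eqref{eq:flux}, $\cP^t$ acts on it by multiplying $F$ by $e^{zt}$. So $E_\zeta$ is invariant, and $\zeta$ is the only eigenvalue of the generator of $\cP^t|_{E_\zeta}$.

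For $\sigma\in\R$ let $Z_\sigma$ be the Hilbert space of those $\psi\in L^2(X_f)$ for which
\[
|\psi|_\sigma^2:=\|\psi\|_{L^2}^2+\int_0^\infty e^{-2\sigma t}\|\cP^t\psi\|_{L^2}^2\,dt<\infty.
\]
For $t\ge1$ we have $\|\cP^t\psi\|_{L^2}^2\le\int_{t-1}^t\|\cP^{t'}\psi\|_{L^2}^2dt'$. Therefore
\begin{equation}\label{eq:Z}
|\cP^t\psi|_\sigma\le Ce^{\sigma t}|\psi|_\sigma\qquad(t\ge0),
\end{equation}
with $C$ uniform for bounded $\sigma$. The space $Z_\sigma$ contains $E_\zeta$ if $\re\zeta<\sigma$, and it meets the sum of the $E_\zeta$ with $\re\zeta>\sigma$ only in $0$.

\begin{proposition}\label{pp:exp}
If $\sigma\in(\sigma_\infty,1)$ is not the real part of a resonance, then $\Lip(X_f)$ embeds continuously in $W_\sigma:=\bigoplus_{\re\zeta>\sigma}E_\zeta\oplus Z_\sigma$.
\end{proposition}

\begin{proof}
Let $\|\psi\|_{\Lip}\le1$ and let $u$ be as in \eqref{eq:flux}. It is bounded. The boundary condition makes it continuous at $t=0$, so the recursion $u=\cM u$ shows that it is Lipschitz on bounded time intervals, uniformly in $\psi$. Take a smooth $\chi$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=1$ for $t\ge1$. Then $v=\chi u-\cM(\chi u)$ is Lipschitz and is supported in $0\le t\le1+\max f$. Its Laplace transform $F(z)=\int e^{-zt}v(\cdot,t)\,dt$ is entire with values in $H^1$. By Plancherel's theorem,
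\[
\int b^2\|F(\sigma'+ib)\|_{(b)}^2\,db\le C\qquad(\sigma\le\sigma'\le1).
\]
For $\re z>0$ the Laplace transform of $\chi u$ is $(1-\cL_z)^{-1}F(z)$.

Let $u_1$ be the sum of the residues \eqref{eq:residue} over $\re\zeta>\sigma$. The Laplace transform of $(\chi u-u_1)\mathbf{1}_{t>0}$ is $(1-\cL_z)^{-1}F(z)$ minus its principal parts at these poles, so it is holomorphic in $\re z\ge\sigma$. The principal parts are $O(1/|b|)$. By Lemma \ref{lm:res} and the last display, this transform is square integrable with values in $L^2(S^1)$ on the lines $\re z=\sigma'\ge\sigma$, uniformly in $\sigma'$ and $\psi$. The Paley-Wiener theorem gives
\[
\int_0^\infty e^{-2\sigma t}\|(\chi u-u_1)(\cdot,t)\|_{L^2}^2\,dt\le C.
\]
The function $\psi_1(x,s)=u_1(x,-s)$ lies in a bounded subset of $\bigoplus_{\re\zeta>\sigma}E_\zeta$, and $|\psi-\psi_1|_\sigma\le C$ by \eqref{eq:flux}.
\end{proof}

\subsection{The Hilbert space}
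Choose $1/2=\sigma_1>\sigma_2>\cdots$ tending to $\sigma_\infty$ and avoiding the real parts of the resonances. Give $E_\zeta$ the norm $|\cdot|_{\sigma_i}$, where $i$ is the largest index with $\sigma_i>\re\zeta$. Give $W_{\sigma_i}$ the norm $\|\cdot\|_i$ of the orthogonal direct sum. Then $W_{\sigma_{i+1}}\subset W_{\sigma_i}$ continuously. Let $C_i$ be the norm of the embedding $\Lip(X_f)\subset W_{\sigma_i}$, and define
\[
W(X_f)=\Big\{\psi\in\bigcap_iW_{\sigma_i}\ \Big|\ \|\psi\|_W^2:=\sum_i\frac{\|\psi\|_i^2}{2^i(1+C_i^2)}<\infty\Big\}.
\]
This is a Hilbert space between $\Lip(X_f)$ and $L^2(X_f)$. It contains every $E_\zeta$, because $\|\cdot\|_i$ is independent of $i$ on $E_\zeta$ for large $i$.

Fix $j$. Then $W(X_f)$ is the direct sum of the finite-dimensional invariant space $\bigoplus_{\re\zeta>\sigma_j}E_\zeta$ and the closed subspace $W(X_f)\cap Z_{\sigma_j}$. For $\psi$ in the latter and $i\ge j$, apply \eqref{eq:Z} to each component of $\psi$ in $W_{\sigma_i}$. This gives $\|\cP^t\psi\|_i\le Ce^{\sigma_jt}\|\psi\|_i$ with $C$ independent of $i$. The norms with $i<j$ are dominated by $\|\cdot\|_j$. So $\cP^t$ is bounded on $W(X_f)$, with essential spectral radius at most $e^{\sigma_jt}$. Letting $j\to\infty$ gives the bound in Theorem \ref{th:space}.

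Finally take $\sigma_j<0$. Every $L^2$ eigenfunction of $\bT_f$ is orthogonal to $Z_{\sigma_j}$. As $\Lip(X_f)$ is dense in $L^2(X_f)$, the eigenfunctions span a finite-dimensional space. By ergodicity the eigenfrequencies form a subgroup of $\R$. This subgroup is finite, hence trivial, and $\bT_f$ is weakly mixing. \qed

\section{Proof of Theorem \ref{th:stable}}

We show that \eqref{eq:K} fails at frequency $b$ with probability at most $\exp(-b^{c})$, where $c>0$ does not depend on $K$. For large $R$ this beats the metric entropy of a ball in $C^R(S^1)$.

\subsection{Two lemmas on perturbations}\label{ss:two}
These lemmas are also used in Section \ref{sec:trig}. Fix $\Lambda$ and $K\ge3$, and put $L=2K+2$ and $A=\Lambda\log\ell$. For $f\in C^1_+(S^1;\Lambda)$, the values of $\sigma$ in \eqref{eq:K} satisfy $|\sigma|\le A$. Below, $B$ is a large power of $2$. We say that $f$ \emph{fails at $B$} if \eqref{eq:K} is false for some $b\in[B,2B]$.

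\begin{lemma}\label{lm:grid}
There is a set $\cG(B)$ of at most $B^{4L}$ tuples $(x,z,k,n)$, with $x\in[0,1)$, $|\sigma|\le A$, $B\le b\le2B$ and $1\le n\le K\log_\ell(2B)$, with the following property. If $f\in C^1_+(S^1;\Lambda)$ fails at $B$, then one of these tuples satisfies
\[
|\cL^n_{z,\tilde f}e_k(x)|\ge\tfrac12B^{1/4}\rho_f(\sigma)^n\qquad\text{whenever }\|\tilde f-f\|_\infty=O(B^{-L}).
\]
\end{lemma}

\begin{proof}
Let $(x,\sigma,b)$ run through a grid of mesh $B^{-L}$, and let $|k|\le(2B)^K$. The moduli of the terms in \eqref{eq:sum} add up to at most $CB^{K/2}\rho_f(\sigma)^n$. A change of $(x,z,f)$ by $O(B^{-L})$ multiplies each term, and also $\rho_f(\sigma)^n$, by $1+O(B^{K-L})$. So the sum changes by $o(\rho_f(\sigma)^n)$.
\end{proof}

Fix $x$ and weights $w_\ba\ge0$. For $\ua=(\ba^1,\dots,\ba^q)\in(\A^n)^q$ put $w_{\ua}=\prod_iw_{\ba^i}$, and let $\nu_{\ua}$ be the sum of the unit masses at the $qn$ points $[\ba^i]_j(x)$, $1\le j\le n$.

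\begin{lemma}\label{lm:gauss}
Let $\gamma$ be a real centered Gaussian function on $S^1$ of bounded variance. For signed measures $\nu$ put $\|\nu\|_\gamma^2=\EE(\int\gamma\,d\nu)^2$. If $|c_\ba|\le w_\ba$, $|\sigma|\le A$, $b\ge B$ and $qn\le B^{1/2}$, then
\[
\EE\Big|\sum_{\ba\in\A^n}c_\ba e^{-zB^{-1/2}s(x,\ba;\gamma)}\Big|^{2q}
\le C\sum_{\ua,\ua'}w_{\ua}w_{\ua'}\exp\Big(-\frac B2\|\nu_{\ua}-\nu_{\ua'}\|_\gamma^2\Big),
\]
where $C$ depends only on $A$ and the law of $\gamma$.
\end{lemma}

\begin{proof}
Expand the power. The expectation of the exponential factor attached to $(\ua,\ua')$ has modulus
\[
\exp\Big(\frac{\sigma^2}{2B}\|\nu_{\ua}+\nu_{\ua'}\|_\gamma^2-\frac{b^2}{2B}\|\nu_{\ua}-\nu_{\ua'}\|_\gamma^2\Big),
\]
and $\|\nu_{\ua}+\nu_{\ua'}\|_\gamma\le Cqn$.
\end{proof}

\subsection{Counting rearrangements of orbits}
Given $m\ge2$, write $\ua\approx\ua'$ if the $qn$ points of $\ua$ can be matched bijectively with those of $\ua'$ at distances at most $\ell^{-2m}$ on $S^1$.

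\begin{proposition}\label{pp:count}
Let $w_\ba=e^{s(x,\ba;\phi)}$ with $\|\phi'\|_\infty\le\Lambda'$, and define $\alpha>0$ by $\ell^\alpha=1+e^{-4\Lambda'}$. If $P:=q(n+m)\le\ell^{\alpha m}$, then
\[
\sum_{\ua\approx\ua'}w_{\ua}w_{\ua'}\le mP^{3q}\big(e^6(m+1)\big)^{P/m}\Big(\sum_{\ba\in\A^n}w_\ba^2\Big)^q.
\]
\end{proposition}

\begin{proof}
By symmetry the left side is at most $\sum_{\ua}w_{\ua}^2\,\#\{\ua'\mid\ua'\approx\ua\}$. Fix $\ua$. Consider the $P$ positions $(i,j)$ with $1\le i\le q$ and $-m<j\le n$. Put $x_{i,j}=[\ba^i]_j(x)$ for $j\ge1$ and $x_{i,j}=\tau^{|j|}(x)$ for $j\le0$, and define $x'_{i,j}$ in the same way from $\ua'$. Extend each matching by the identity on the positions with $j\le0$. For $v\in\Z/\ell^m\Z$, let $N(v)$ be the number of positions with $x_{i,j}$ in the cell $\ell^{-m}[v,v+1)$. Put $N^*(v)=N(v-2)+\dots+N(v+2)$.

We first bound the number of $\ua'\approx\ua$. For $y\in S^1$, let $\br(y)$ be the number of points of $\tau^{-m}(y)$ that lie within $\ell^{-2m}$ of some $x_{i,j}$ with $j\ge1$. Different preimages need different positions $(i,j)$, and for each of them $x_{i,j-m}$ is within $\ell^{-m}$ of $y$. So $\br(y)\le N^*(v)$ if $y$ is within $\ell^{-2m}$ of the cell $v$. Using the matching, we get
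\[
\prod_i\prod_{-m<j\le n-m}\br(x'_{i,j})\le\Pi:=\prod_vN^*(v)^{N(v)}\le e^{6P}\prod_vN(v)!.
\]
The last step uses $(N^*/N)^N\le e^{N^*}$ and $N^N\le e^NN!$.

Hence, for each $\ua'\approx\ua$, there is a residue class of $j$ modulo $m$ over which the product of the $\br(x'_{i,j})$ is at most $\Pi^{1/m}$. Fix such a class, and choose the points $x'_{i,j}$ in it one after another. Those with $j\le0$ are known, and given $x'_{i,j}$ there are at most $\br(x'_{i,j})$ possibilities for $x'_{i,j+m}$. So the reciprocals of the products, summed over all sequences of choices, add up to at most $1$. Thus at most $\Pi^{1/m}$ sequences have product at most $\Pi^{1/m}$. Each endpoint $x'_{i,n}$ is then a preimage of order less than $m$ of a known point, and it is within $\ell^{-2m}$ of a point of $\ua$. This leaves at most $P$ possibilities for it. The endpoints determine $\ua'$, so
\begin{equation}\label{eq:fiber}
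\#\{\ua'\mid\ua'\approx\ua\}\le mP^qe^{6P/m}\Big(\prod_vN(v)!\Big)^{1/m}.
\end{equation}

Now choose $\ua$ at random with probability proportional to $w_{\ua}^2$, and reveal its letters in the lexicographic order of the positions. By \eqref{eq:dist}, the conditional probabilities of any two values of the next letter have ratio at most $e^{4\Lambda'}$. So each is at most $\ell^{-\alpha}$. We have $\prod_vN(v)!=\prod_{i,j}N_{i,j}$, where $N_{i,j}$ is the number of positions up to and including $(i,j)$ whose points lie in the cell of $x_{i,j}$. The factors with $j<m$ contribute at most $P^{2qm}$.

For $j\ge m$ the cell of $x_{i,j}$ is given by the letters at $(i,j-m+1),\dots,(i,j)$. Given all earlier letters, the points up to position $(i,j-m)$ are known, and each of them shares the cell of $x_{i,j}$ with probability at most $\ell^{-\alpha m}$. So the conditional expectation of $N_{i,j}$ is at most $m+P\ell^{-\alpha m}\le m+1$. The product of the $N_{i,j}$ with $j\ge m$ in one residue class therefore has expectation at most $(m+1)^{P/m}$. H\"older's inequality over the $m$ classes gives
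\[
\EE\Big[\Big(\prod_vN(v)!\Big)^{1/m}\Big]\le P^{2q}(m+1)^{P/m}.
\]
Together with \eqref{eq:fiber}, this proves the proposition.
\end{proof}

\subsection{The end of the proof}
Let $\alpha$ be as in Proposition \ref{pp:count} for $\Lambda'=A(\Lambda+1)$, and fix an integer
\[
R\ge50(r+2)/\alpha.
\]
Note that $R\ge150$, and that $R$ does not depend on $K$. Put $q=\lfloor B^{5/R}\rfloor$.

\begin{lemma}\label{lm:moment}
Let $B$ be large, $(x,z,k,n)\in\cG(B)$ and $\|f_1'\|_\infty\le\Lambda+1$. If $|c_\ba|\le w_\ba:=\ell^{-n}e^{-\sigma s(x,\ba;f_1)}$, then
\[
\Big(\EE\Big|\sum_{\ba\in\A^n}c_\ba e^{-zB^{-1/2}s(x,\ba;g)}\Big|^{2q}\Big)^{1/2q}\le B^{1/8}\rho_{f_1}(\sigma)^n.
\]
\end{lemma}

\begin{proof}
Let $m$ be the largest integer with $\ell^{8(r+2)m}\le B$, and put $\delta=\ell^{-2m}$. Suppose that $\ua\not\approx\ua'$. By Hall's marriage theorem, some finite set $Y\subset S^1$ carries more $\nu_{\ua'}$-mass than its $\delta$-neighborhood carries $\nu_{\ua}$-mass. Take $0\le\varphi\le1$ supported in that neighborhood, with $\varphi=1$ on $Y$ and $\|\varphi\|_{C^{r+2}}\le C\delta^{-r-2}$. The measure $\nu=\nu_{\ua'}-\nu_{\ua}$ has total mass zero, and $\|\nu\|_g^2=\sum_{k\ge1}k^{-2r-4}|\hat\nu(k)|^2$. Therefore
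\[
1\le\int\varphi\,d\nu\le C\delta^{-r-2}\|\nu\|_g\le CB^{1/4}\|\nu\|_g.
\]
In Lemma \ref{lm:gauss} these pairs contribute at most $Ce^{-cB^{1/2}}(\ell^n\sum_\ba w_\ba^2)^q$. This is less than $(\sum_\ba w_\ba^2)^q$ for large $B$.

To the other pairs we apply Proposition \ref{pp:count}, as we may since $P\le B^{6/R}\le\ell^{\alpha m}$. The ratio $P/(qm)$ is bounded in terms of $K$ and $r$. So the left side in the lemma is at most $B^{9/R}(\log B)^C\rho_{f_1}(\sigma)^n$.
\end{proof}

Fix an integer $H$. By the Borel-Cantelli lemma, it suffices to show that the following event has outer probability $O(B^{-1/4})$: some $f=f_0+g+h\in C^1_+(S^1;\Lambda)$ with $\|h\|_{C^R}\le H$ fails at $B$. Indeed, we may then intersect over all $K$ and $H$.

Let $\mathcal{N}$ be the set of real trigonometric polynomials of degree at most $B^{3/R}$ whose Fourier coefficients lie in $B^{-3}(\Z+i\Z)$ and have modulus at most $H+1$. Then $\#\mathcal{N}\le\exp(B^{4/R})$. For each $h$ as above there is $h_0\in\mathcal{N}$ with
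\begin{equation}\label{eq:eta}
|\hat h(k)-\hat h_0(k)|\le\eta_k:=H\min\{B^{-3},|k|^{-R}\},\qquad\sum_k(1+|k|)\eta_k\le B^{-2}.
\end{equation}
Realize $g$ as $(1-B^{-1})^{1/2}g_1+B^{-1/2}g_2$, where $g_1,g_2$ are independent copies of \eqref{eq:g}. Outside an event of probability $O(B^{-1/4})$ we have $\|g_2\|_{C^1}\le B^{1/4}$. In that case $f$ is within $O(B^{-1/4})$, in the $C^1$ norm, of
\[
f_1=f_0+(1-B^{-1})^{1/2}g_1+h_0.
\]
Thus $\|f_1'\|_\infty\le\Lambda+1$, and $\rho_f(\sigma)^n\ge\frac12\rho_{f_1}(\sigma)^n$ for the tuples in $\cG(B)$.

Condition on $g_1$. Fix $h_0\in\mathcal{N}$ with $\|f_1'\|_\infty\le\Lambda+1$ and a tuple in $\cG(B)$, and let $c_\ba$ be the terms of the sum \eqref{eq:sum} for $\cL^n_{z,f_1}e_k(x)$. Expand $e^{-zs(x,\ba;h-h_0)}$ in a power series and $h-h_0$ in a Fourier series. For every $h$ satisfying \eqref{eq:eta} we obtain $|\cL^n_{z,f}e_k(x)|\le\Xi$, where
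\[
\Xi=\sum_{J\ge0}\frac{|z|^J}{J!}\sum_{k_1,\dots,k_J}\eta_{k_1}\cdots\eta_{k_J}
\Big|\sum_\ba c_\ba e^{-zB^{-1/2}s(x,\ba;g_2)}\prod_{i=1}^Js(x,\ba;e_{k_i})\Big|
\]
does not depend on $h$. The last product has modulus at most $n^J$. So Lemma \ref{lm:moment} and Minkowski's inequality give
\[
(\EE\,\Xi^{2q})^{1/2q}\le\exp\Big(|z|n\sum_k\eta_k\Big)B^{1/8}\rho_{f_1}(\sigma)^n\le2B^{1/8}\rho_{f_1}(\sigma)^n.
\]
Hence the event $\Xi\ge\frac14B^{1/4}\rho_{f_1}(\sigma)^n$ has probability at most $e^{-q}$. If $\|g_2\|_{C^1}\le B^{1/4}$ and some $f$ fails at $B$, then by Lemma \ref{lm:grid} this event occurs for some $h_0$ and some tuple. The total probability is therefore at most
\[
O(B^{-1/4})+B^{4L}\exp(B^{4/R}-q)=O(B^{-1/4}).
\]
This proves Theorem \ref{th:stable}. \qed

\section{Proof of Theorem \ref{th:trig}}\label{sec:trig}

The number of parameters is now fixed while the frequency tends to infinity, so the perturbation cannot locate the individual points of an orbit. We replace Proposition \ref{pp:count} by a mean value estimate for Birkhoff sums. Constants in this section may depend on $d$.

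\subsection{A mean value estimate}
Let $F:S^1\to\R^{2d+1}$ have the components $1$, $\cos2\pi kx$ and $\sin2\pi kx$, $1\le k\le d$. Put $V(x,\ba)=s(x,\ba;F)$, so that $s(x,\ba;p)=p\cdot V(x,\ba)$ for $p\in\cT_d\cong\R^{2d+1}$. Then
\begin{equation}\label{eq:dV}
\partial_yV(y,\ba)=\sum_{j=1}^{|\ba|}\ell^{-j}F'([\ba]_j(y)).
\end{equation}
For a finite positive measure $\lambda$ on $\R^{2d+1}$ put $\|\lambda\|_N^2=\sum_Q\lambda(Q)^2$, where $Q$ runs over the half-open grid cubes of side $\ell^{-N}$. Since $2\lambda(Q)\lambda(Q')\le\lambda(Q)^2+\lambda(Q')^2$,
\begin{equation}\label{eq:schur}
\iint(1+\ell^N|v-v'|)^{-2d-2}\,d\lambda(v)\,d\lambda(v')\le C\|\lambda\|_N^2.
\end{equation}
Given $x\in[0,1)$ and $\phi$, let
\[
\lambda_n=\sum_{\ba\in\A^n}e^{s(x,\ba;\phi)}\delta_{V(x,\ba)}.
\]

\begin{proposition}\label{pp:mean}
There is $C_*=C_*(\ell)$ such that, for all positive integers $q,K$ and all $d\ge(2qK)^{C_*K}$,
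\[
\|\lambda_{n_1}*\dots*\lambda_{n_q}\|_N^2\le C\ell^{qN/4}e^{(n_1+\dots+n_q)\Pr(2\phi)}\qquad\text{for }n_1,\dots,n_q\le KN.
\]
Here $C$ depends only on $\ell,q,K,d$ and a bound for $\|\phi'\|_\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:trig}]
Write $f_p=f_0+p$. It is enough to consider $p$ in a closed ball $U$ on which $f_p\in C^1_+(S^1;\Lambda)$. We use the notation of Subsection \ref{ss:two}. Put $q=3(\kappa+5)L$, and define $N$ by $\ell^N\le B^{1/2}<\ell^{N+1}$. The tuples in $\cG(B)$ have $n\le3KN$. For a suitable $C_0$, Proposition \ref{pp:mean} applies with this $q$ and with $3K$ in place of $K$.

Let $\gamma$ be a standard Gaussian vector in $\cT_d$, and let $p_0\in U$. Lemma \ref{lm:gauss}, \eqref{eq:schur} and Proposition \ref{pp:mean} give, for each tuple,
\[
\EE\,|\cL^n_{z,f_p}e_k(x)|^{2q}\le CB^{q/8}\rho_{f_{p_0}}(\sigma)^{2qn},\qquad p=p_0+B^{-1/2}\gamma.
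\]
On the ball of radius $2B^{-1/2}$ about $p_0$, normalized Lebesgue measure is at most a constant times the law of $p$, and $\rho_{f_p}(\sigma)^n$ is comparable with $\rho_{f_{p_0}}(\sigma)^n$. Let $U(B)$ be the set of $p\in U$ for which $f_p$ fails at $B$. Cover $U$ by balls of radius $B^{-1/2}$ with bounded overlap. By Lemma \ref{lm:grid} and Chebyshev's inequality, the $B^{-L}$-neighborhood of $U(B)$ has measure at most $CB^{4L-3q/8}\le CB^{-(\kappa+1)L}$. So $U(B)$ is covered by $CB^{(2d-\kappa)L}$ balls of radius $B^{-L}$. It follows that the set of $p$ lying in infinitely many $U(B)$ has zero $(2d+1-\kappa)$-dimensional Hausdorff measure.
\end{proof}

The idea behind Proposition \ref{pp:mean} is to cut a word at some place. The letters after the cut define a curve $y\mapsto V(y,\ba)$, and the letters before it select a point $y$. We show that one of two things happens, up to few choices. Either the point and the value of the sum determine the next letters, or the curve determines the previous letters. This alternative is modeled on the broad and narrow cases of Bourgain and Guth \cite{BG}.

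\subsection{A coloring lemma}
The next lemma is a dual form, in the spirit of \cite{CHV}, of Guth's multiscale proof \cite{Gu} of the multilinear Kakeya inequality of Bennett, Carbery and Tao \cite{BCT}. (That inequality is applied to a different problem of ergodic theory in \cite{DDZ}.)

Let $D\ge2$, $M=3^{D^2}$ and $\delta=M^{-J}$ with an integer $J\ge1$. A \emph{$k$-tube} is a set $\Gamma\subset\R^D$ of diameter at most $1$ such that
\[
|u_i-u'_i|\le M^{-1}|u_k-u'_k|+\delta\qquad\text{for $u,u'\in\Gamma$ and $i\ne k$.}
\]

\begin{lemma}\label{lm:color}
Any finite set $X\subset\R^D$ can be colored with the colors $1,\dots,D$ so that, for each $k$, the points of color $k$ in any $k$-tube lie in at most $2^D(\#X/\delta)^{1/D}$ grid cubes of side $\delta$.
\end{lemma}

\begin{proof}
For $u\in X$, $1\le j\le J$ and $0\le k\le D$, let $Q_{j,k}(u)$ be the half-open grid box containing $u$ whose first $k$ sides have length $M^{-j}$ and whose other sides have length $M^{1-j}$. Put
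\[
p_{j,k}(u)=\frac{\#(X\cap Q_{j,k}(u))}{\#(X\cap Q_{j,k-1}(u))},\qquad p_k(u)=\prod_{j=1}^Jp_{j,k}(u).
\]
The product $\prod_kp_k(u)$ telescopes and is at least $1/\#X$. Give $u$ a color $k$ with $p_k(u)\ge(\#X)^{-1/D}$.

The number $p_{j,k}(u)$ depends only on the cube of side $M^{-j}$ that contains $u$. Let $\Gamma$ be a $k$-tube. Inside one cube of side $M^{1-j}$, consider the cubes of side $M^{-j}$ that meet $\Gamma\cap X$. For each $i\ne k$ their $i$th sides take at most three values. When all these sides are fixed, the cubes have the same box $Q_{j,k-1}$ and disjoint boxes $Q_{j,k}$, so their values of $p_{j,k}$ add up to at most $1$. The total is therefore at most $3^{D-1}$. Since $\Gamma$ meets at most $2^D$ unit cubes, induction on $j$ shows that the sum of $p_k$ over the cubes of side $\delta$ meeting $\Gamma\cap X$ is at most $2^D3^{DJ}=2^D\delta^{-1/D}$. The lemma follows.
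\end{proof}

\subsection{Transversality and short lists}
Fix $D\ge2$, $m\ge1$ and $d\ge\ell^{3m}$. The first lemma is a quantitative relative of the construction of perturbations in \cite[Section 3]{T1}.

\begin{lemma}\label{lm:trans}
There is $C_1\ge1$ with the following property. Let $y\in[0,1]$, and take $9mD$ words of a common length $n\ge m$ with distinct prefixes of length $m$. Then there are $D$ of them, $\bc_1,\dots,\bc_D$, and a linear map $\pi:\R\times\R^{2d+1}\to\R^D$ with $\|\pi\|\le C_1$ that sends $(1,\partial_yV(y,\bc_k))$ to the $k$th basis vector for each $k$.
\end{lemma}

\begin{proof}
For the given words $\bc$, the points $y_\bc=[\bc]_m(y)$ are $\ell^{-m}$-separated on $S^1$. Draw an arrow from $\bc$ to $\bc'\ne\bc$ if some $[\bc]_j(y)$ with $1\le j\le4m$ is at distance less than $\ell^{-m}/2$ from $y_{\bc'}$. At most $4m$ arrows leave each word. So every subgraph has a vertex of degree at most $8m$, and the graph can be properly colored with $9m$ colors. Hence there are words $\bc_1,\dots,\bc_D$ with no arrows among them.

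The function $\Phi(x)=((1+\re e_1(x))/2)^d$ belongs to $\cT_d$ and satisfies $0\le\Phi\le\Phi(0)=1$. At distance at least $\ell^{-m}/2$ from $0$, it is at most $\exp(-2d\ell^{-2m})\le\ell^{-4m}$. So the matrix
\[
S_{kl}=\sum_{j=1}^n\ell^{-j}\Phi([\bc_l]_j(y)-y_{\bc_k})
\]
has diagonal entries at least $\ell^{-m}$ and other entries in $[0,2\ell^{-4m}]$. As $D\le\ell^m$, it is diagonally dominant, and its inverse is bounded in terms of $\ell$ and $m$.

Let $\varphi_k\in\cT_d$ be the primitive of $\Phi(\cdot-y_{\bc_k})-\int\Phi$ with mean zero, and let $c=\sum_{j\le n}\ell^{-j}\int\Phi$. By \eqref{eq:dV}, the linear map $(t,v)\mapsto(ct+\varphi_k\cdot v)_k$ sends $(1,\partial_yV(y,\bc_l))$ to the $l$th column of $S$. Its composition with $S^{-1}$ is the required map $\pi$.
\end{proof}

\begin{lemma}\label{lm:list}
For each $C_2\ge1$ there is $C$ with the following property. Let $N\ge1$, $n\ge m$ and $Y=\ell^{-N}\Z\cap[0,1)$. Consider a finite family of curves
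\[
G_\theta(y)=v_\theta+V(y,\ba_\theta),\qquad v_\theta\in\R^{2d+1},\quad\ba_\theta\in\A^n,\quad\theta\in\Theta.
\]
Then there are sets $\cE(\theta)\subset Y$ with $\#\cE(\theta)\le C(\ell^{2N}\#\Theta)^{1/D}$ such that, for all $y\in Y$ and $v\in\ell^{-N}\Z^{2d+1}$,
\[
\#\big\{[\ba_\theta]_m\ \big|\ y\notin\cE(\theta),\ |G_\theta(y)-v|\le C_2\ell^{-N}\big\}<9mD.
\]
\end{lemma}

\begin{proof}
We may assume that $N$ is large, since otherwise we can take $\cE(\theta)=Y$. Let $\delta$ be the smallest power of $1/M$ with $\delta\ge4C_1C_2\ell^{-N}$. Say that $(y,v)\in Y\times\ell^{-N}\Z^{2d+1}$ \emph{lies on} $\theta$ if $|G_\theta(y)-v|\le C_2\ell^{-N}$. The set $X$ of points that lie on some $\theta$ has at most $C\ell^N\#\Theta$ elements.

Take a large integer $m'\ge m$, independent of $N$ and $n$, and write $\ba^\flat=[\ba]_{\min\{m',n\}}$. Divide $[0,1)$ into intervals $I$ of length $\ell^{-m'}$, with left endpoints $y_I$. By \eqref{eq:dV} we can choose $m'\ge2$ so that
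\begin{equation}\label{eq:flat}
|\partial_yV(y,\ba)-\partial_yV(y_I,\ba^\flat)|\le(2MC_1)^{-1}\qquad(y\in I).
\end{equation}
A \emph{frame} is a tuple $(I,\bc_1,\dots,\bc_D)$, with words of length $\min\{m',n\}$, that admits a map $\pi$ as in Lemma \ref{lm:trans} at the point $y_I$. The number of frames is bounded independently of $N$ and $n$. For each frame fix such a $\pi$, color $\pi(X)$ by Lemma \ref{lm:color}, and pull the coloring back to $X$. Put $y$ in $\cE(\theta)$ if there are a frame with $y\in I$, an index $k$ with $\bc_k=\ba_\theta^\flat$, and a point $(y,v)$ on $\theta$ that has color $k$ for this frame.

To bound $\#\cE(\theta)$, fix the frame and $k$. By \eqref{eq:flat}, the derivative of $y\mapsto\pi(y,G_\theta(y))$ on $I$ is within $1/(2M)$ of the $k$th basis vector. Let $(y,v)$ and $(y',v')$ lie on $\theta$ with $y,y'\in I$. Their images $u,u'$ under $\pi$ satisfy
\[
|u_k-u'_k|\ge\frac{|y-y'|-\delta}{2},\qquad|u_i-u'_i|\le\frac{|y-y'|}{2M}+\frac\delta2\quad(i\ne k),
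\]
and $|u-u'|\le1$. So these images form a $k$-tube, and those in one cube of side $\delta$ come from at most $3\delta\ell^N+1\le C$ values of $y$. Lemma \ref{lm:color} now gives the bound on $\#\cE(\theta)$.

Finally, suppose that $(y,v)$ lies on $9mD$ curves $\theta$ with distinct prefixes $[\ba_\theta]_m$. By Lemma \ref{lm:trans}, the words $\ba_\theta^\flat$ of $D$ of them form a frame with the interval $I\ni y$. If $(y,v)$ has color $k$ for this frame, then $y\in\cE(\theta)$ for the $k$th of these curves. This proves the last claim.
\end{proof}

\subsection{The proof of Proposition \ref{pp:mean}}
Put $D=10(K+1)(qK+2)$, and choose $m=O(K\log(2qK))$ with $(9mD)^{10K}\le\ell^m$. Then $d\ge\ell^{3m}$ for a suitable $C_*$. For $\ua=(\ba^1,\dots,\ba^q)\in\A^{n_1}\times\dots\times\A^{n_q}$ put $V(\ua)=\sum_hV(x,\ba^h)$ and $w_{\ua}=\prod_he^{s(x,\ba^h;\phi)}$. We have to bound
\begin{equation}\label{eq:energy}
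\sum_Q\Big(\sum_{V(\ua)\in Q}w_{\ua}\Big)^2.
\end{equation}

Read the letters of $\ua$ in order, word after word. A \emph{cut} is a pair $(h,i)$ where $i$ is a multiple of $m$ and $0\le i\le n_h-m$. It splits $\ua$ into the \emph{head} $(\ba^1,\dots,\ba^{h-1},[\ba^h]_i)$ and the remaining \emph{tail} $\theta$. Let $\ba_\theta$ be the part of $\ba^h$ in the tail, and let $v_\theta=\sum_{h'>h}V(x,\ba^{h'})$. Let $y\in Y$ be the point $[\ba^h]_i(x)$ truncated to $N$ digits. By \eqref{eq:dV},
\begin{equation}\label{eq:split}
V(\ua)=V(\text{head})+G_\theta(y)+O(\ell^{-N}).
\end{equation}
For each cut we apply Lemma \ref{lm:list}, with a large constant $C_2$, to the family of all tails. It has at most $\ell^{qKN}$ members. Call the cut \emph{exceptional} for $\ua$ if $y\in\cE(\theta)$.

In each word $\ba^h$ select exceptional cuts $i_1>i_2>\cdots$ as follows: $i_1$ is the largest one, and $i_{j+1}$ is the largest one not exceeding $i_j-N$. At most $K+1$ cuts are selected in each word. \emph{Mark} the positions of $\ba^h$ that lie in the intervals $(i_j-N,i_j]$. Divide the tuples into classes according to their selected cuts. There are at most $(KN+2)^{q(K+1)}$ classes, and within a class $\mathcal{W}$ the following two statements hold.

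\smallskip
(a) \emph{At most $C\ell^{qN/10}$ tuples in $\mathcal{W}$ have given unmarked letters.}

Reconstruct the tuple from its end backwards. On reaching a selected cut we know the tail $\theta$. The marked letters just before the cut are leading digits of $y\in\cE(\theta)$. So there are at most $(C\ell^{(qK+2)N/D})^{q(K+1)}\le C'\ell^{qN/10}$ possibilities in all.

\smallskip
(b) \emph{At most $C\ell^{qN/10}$ tuples in $\mathcal{W}$ have given marked letters and have $V(\ua)$ in a given cube $Q$.}

Reconstruct the tuple from its beginning, in blocks of $m$ letters. If a cut is exceptional but not selected, the block after it is entirely marked. The blocks after selected cuts, and the incomplete blocks at the ends of the words, contain a bounded number of letters. Every other block that is not entirely marked follows a cut that is not exceptional. At such a cut we know the head, hence $y$, and by \eqref{eq:split} we know a point $v\in\ell^{-N}\Z^{2d+1}$ with $|G_\theta(y)-v|\le C_2\ell^{-N}$. By Lemma \ref{lm:list} the block has fewer than $9mD$ possible values. The total is at most $C(9mD)^{qKN/m}\le C\ell^{qN/10}$.

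\smallskip
Let $\mathbf{u}$ and $\mathbf{v}$ be the marked and the unmarked letters of $\ua\in\mathcal{W}$. Each word consists of at most $2K+3$ runs of marked or unmarked letters. Let $w'(\mathbf{u})$ be the product of $e^{s(0,\bc;\phi)}$ over the marked runs $\bc$, and let $w''(\mathbf{v})$ be the same product over the unmarked runs. By \eqref{eq:dist},
\[
w_{\ua}\le Cw'(\mathbf{u})w''(\mathbf{v}),\qquad
\sum_{\mathbf{u}}w'(\mathbf{u})^2\sum_{\mathbf{v}}w''(\mathbf{v})^2\le Ce^{(n_1+\dots+n_q)\Pr(2\phi)}.
\]
Put $\mathcal{W}_Q=\{\ua\in\mathcal{W}\mid V(\ua)\in Q\}$. We use the Schwarz inequality, then (b) for the first factor, and then (a) for the sum of the second factor over $Q$:
\begin{align*}
\sum_Q\Big(\sum_{\mathcal{W}_Q}w_{\ua}\Big)^2
&\le C\sum_Q\Big(\sum_{\mathcal{W}_Q}w'(\mathbf{u})^2\Big)\Big(\sum_{\mathcal{W}_Q}w''(\mathbf{v})^2\Big)\\
&\le C\ell^{qN/5}\sum_{\mathbf{u}}w'(\mathbf{u})^2\sum_{\mathbf{v}}w''(\mathbf{v})^2.
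\end{align*}
The sum \eqref{eq:energy} is at most the largest of these sums times the square of the number of classes. That number is polynomial in $N$, so the proposition follows. \qed

\appendix

\section{Proof of Theorem \ref{th:lower}}\label{sec:lower}

Fix $\Lambda$ and a nonzero $C^\infty$ function $\beta:\R\to[0,1]$ with compact support in $(0,1/\Lambda)$. Put $\psi_b(x,s)=\beta(s)e^{-ibs}$. Given $\gamma>0$ and a large integer $j$, put $N=\lfloor\gamma j\rfloor$, $H=\ell^N$ and
\[
I_j(f)=\sup\big\{\|\cP^t_f\psi_b\|_{L^2}\ \big|\ |t-j|\le2\Lambda,\ H^4\le|b|\le H^5\big\}.
\]
This is a Borel function of $f\in C^1_+(S^1;\Lambda)$.

\begin{proposition}\label{pp:lower}
For each $\Lambda$ and $\gamma$ there is $d$ such that, for any $f_0\in C^1(S^1)$ and almost every $p\in\cT_d$ with $f_p=f_0+p\in C^1_+(S^1;\Lambda)$,
\[
\liminf_{j\to\infty}\mu(f_p)^{-j}I_j(f_p)>0.
\]
\end{proposition}

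\begin{proof}
Let $K=\lceil2\Lambda/\gamma\rceil$, and take $d$ so that Proposition \ref{pp:mean} applies with $q=1$ and $q=2$. Let $p$ range over a closed ball $U$ of parameters with $f_p\in C^1_+(S^1;\Lambda)$. For $x\in[0,1)$, $t\in[j-1,j+\Lambda]$ and words $\ba$ of any length, put
\[
s_\ba=s_\ba(p)=s(x,\ba;f_p),\qquad c_\ba=\ell^{-|\ba|}\beta(s_\ba-t),\qquad V_\ba=V(x,\ba).
\]
Only words with $|\ba|\le KN$ have $c_\ba\ne0$, and we consider only these. For them $|V_\ba|\le Cj$, and $\sum c_\ba\le Cj$. The sum $\Sigma(x,t,b)=\sum_\ba c_\ba e^{-ibs_\ba}$ satisfies
\begin{equation}\label{eq:Sigma}
\cP^{t+s}_{f_p}\psi_b(x,s)=e^{ibt}\,\Sigma(x,t,b).
\end{equation}

Take even functions $\chi_0,\chi_1\in C^\infty_c(\R)$ as follows. The function $\chi_0\ge0$ is supported in $[-1,1]$ and has integral $1$ and nonnegative Fourier transform. The function $\chi_1$ has values in $[0,1]$ and equals $1$ on $[-1,1]$. Then $\chi(b)=H^{-5}\chi_0(b/H^5)(1-\chi_1(b/H^4))$ is supported in $H^4\le|b|\le H^5$. Its Fourier transform $\hat\chi(u)=\int\chi(b)e^{-ibu}db$ satisfies, for every $M$,
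\begin{equation}\label{eq:chi}
\hat\chi(0)\ge\tfrac12,\qquad\hat\chi\ge-CH^{-1},\qquad|\hat\chi(u)|\le C_MH^{-M}\quad\text{for }|u|\ge H^{-2}.
\end{equation}
We have
\[
\int|\Sigma|^2\chi\,db=\sum_{\ba,\ba'}c_\ba c_{\ba'}\hat\chi(s_\ba-s_{\ba'}).
\]
Call a pair \emph{near} if $|V_\ba-V_{\ba'}|\le H^{-1}$, and \emph{far} otherwise.

Cover $U$, with bounded overlap, by balls $U_*$ of radius $1/j$ with centers $p_*\in U$. For one of them put $\mu_*=\mu(f_{p_*})$ and $\phi=-\log\ell-f_{p_*}\log\mu_*$, so that $\Pr(2\phi)=0$. Let $w_\ba=e^{s(x,\ba;\phi)}$. On the tripled ball $3U_*$, the numbers $s_\ba$ vary by $O(1)$ and $\mu(f_p)^j$ is comparable with $\mu_*^j$. Hence $\ell^{-|\ba|}\le C\mu_*^jw_\ba$ whenever $c_\ba\ne0$ somewhere on $3U_*$. By Proposition \ref{pp:mean}, the measure $\lambda=\sum_{n\le KN}\lambda_n$ satisfies
\begin{equation}\label{eq:24}
\|\lambda\|_N^2\le Cj^2H^{1/4},\qquad\|\lambda*\lambda\|_N^2\le Cj^4H^{1/2}.
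\end{equation}

\emph{The diagonal.} Consider the words $\ba$ at which $s_\ba(p)$ first reaches $j$. Every long word has exactly one of them as a prefix, and they satisfy $j\le s_\ba\le j+\Lambda$. By \eqref{eq:dist}, the sum of $w_\ba^2$ over these words is bounded below. So the sum of $\ell^{-2|\ba|}$ over them is at least $c\mu_*^{2j}$, and
\begin{equation}\label{eq:diag}
\int_{j-1}^{j+\Lambda}\sum_\ba c_\ba^2\,dt\ge c\,\mu(f_p)^{2j}.
\end{equation}

\emph{Near pairs.} By \eqref{eq:chi}, \eqref{eq:schur} and \eqref{eq:24}, the near pairs with $\ba\ne\ba'$ contribute at least $-Cj^2H^{-3/4}\mu_*^{2j}$.

\emph{Far pairs.} Let $Y(p)$ be their contribution. For $p_0\in2U_*$, let $\mathcal{S}(p_0)$ be the set of far pairs with $|s_\ba(p_0)-s_{\ba'}(p_0)|\le2H^{-2}$. For $|p-p_0|\le H^{-3}$, \eqref{eq:chi} gives
\[
Y(p)=\int Y_b(p)\chi(b)\,db+O(H^{-M}),\qquad
Y_b(p)=\sum_{(\ba,\ba')\in\mathcal{S}(p_0)}c_\ba c_{\ba'}e^{-ib(s_\ba-s_{\ba'})}.
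\]
Average $|Y_b|^2$ against a smooth bump function of radius $H^{-3}$ and integral $1$ centered at $p_0$. The phases are affine in $p$, each derivative of the amplitudes costs $O(H^3)$, and $|b|\ge H^4$. Integration by parts therefore bounds the average by
\[
C\mu_*^{4j}\sum_{(\ba,\ba')\in\mathcal{S}(p_0)}\ \sum_{\bc,\bc'}
\frac{w_\ba w_{\ba'}w_\bc w_{\bc'}}{(1+H|V_\ba-V_{\ba'}-V_\bc+V_{\bc'}|)^{2d+2}}.
\]
A given far pair belongs to $\mathcal{S}(p_0)$ only for $p_0$ in a slab of width at most $4/H$, which fills a fraction $O(j/H)$ of $2U_*$. Average over $p_0$, and use the Schwarz inequality in $b$, \eqref{eq:schur} and \eqref{eq:24}. Since $\mu_*^{-j}$ is bounded by a fixed power of $H$, the error $O(H^{-M})$ is harmless. We find that the mean of $|Y|^2$ over $U_*$ is at most $Cj^5H^{-1/2}\mu_*^{4j}$.

This bound is uniform in $x$, $t$ and $U_*$, and $\sum_jj^5H^{-1/2}<\infty$. Hence $\iint|Y|\,dx\,dt=o(\mu(f_p)^{2j})$ for almost every $p\in U$. For such $p$ and large $j$, \eqref{eq:diag} and the estimate of the near pairs give
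\[
\iiint|\Sigma|^2\chi\,db\,dx\,dt\ge c\,\mu(f_p)^{2j}.
\]
By \eqref{eq:Sigma}, the left side is at most $CI_j(f_p)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Outside a negligible set, the conclusion of Proposition \ref{pp:lower} holds for every $\Lambda$ with $f\in C^1_+(S^1;\Lambda)$ and every rational $\gamma>0$. Take such an $f$. Suppose that some $\cP^{t_1}$ has essential spectral radius less than $\tilde\mu^{t_1}$ on $W$, where $\tilde\mu<\mu(f)$. Let $\Pi$ be its spectral projection for the eigenvalues of modulus at least $\tilde\mu^{t_1}$.

The finite-dimensional space $E=\Pi W$ is invariant under $\cP^t$ for large $t$. Since $\cP^{t_1}E=E$, it is invariant for all $t\ge0$, and $\cP^t|_E=e^{tG}$ for a linear map $G$ by strong continuity in $L^2$. Consider the smooth functions supported in $S^1\times J$, where $J\subset(0,1/\Lambda)$ is a compact neighborhood of the support of $\beta$. By the closed graph theorem, they satisfy $\|\psi\|_W\le C\|\psi\|_{C^k}$ for some $k$. As $\cP^t$ contracts $L^2$, this gives
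\[
\|\cP^t(1-\Pi)\psi_b\|_{L^2}\le C|b|^k\tilde\mu^t\qquad(t\ge0,\ |b|\ge1).
\]

If $\psi$ is smooth and supported in the interior of $S^1\times J$, then $\cP^t\psi(x,s)=\psi(x,s-t)$ for small $t$. Moreover $\Pi\cP^t\psi=e^{tG}\Pi\psi$, as one sees by applying a high power of $\cP^{t_1}$, which is injective on $E$. Differentiation gives $G\Pi\psi=-\Pi\partial_s\psi$. Using this $M$ times, we get for large $|b|$
\[
\Pi\psi_b=(ib-G)^{-M}\Pi\big(\beta^{(M)}(s)e^{-ibs}\big)=O(|b|^{k-M}).
\]
Consequently $I_j(f)\le C\ell^{5k\gamma j}\tilde\mu^j+C_M\ell^{-M\gamma j}$ for every $M$. Choose $\gamma$ with $\ell^{5k\gamma}\tilde\mu<\mu(f)$, and then $M$ with $\ell^{-M\gamma}<\mu(f)$. Then $\mu(f)^{-j}I_j(f)\to0$, which contradicts Proposition \ref{pp:lower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCT} J. Bennett, A. Carbery \& T. Tao, \textit{On the multilinear restriction and Kakeya conjectures}, Acta Math. {\bf 196} (2006), 261--302.

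\bibitem{BG} J. Bourgain \& L. Guth, \textit{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. {\bf 21} (2011), 1239--1295.

\bibitem{CHV} A. Carbery, T. S. H\"anninen \& S. I. Valdimarsson, \textit{Multilinear duality and factorisation for Brascamp-Lieb-type inequalities with applications}, arXiv:1809.02449.

\bibitem{DDZ} J. DeWitt, D. Dolgopyat \& Z. Zhang, \textit{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.

\bibitem{DP} D. Dolgopyat \& M. Pollicott, \textit{Addendum to `Periodic orbits and dynamical spectra'}, Ergodic Theory Dynam. Systems {\bf 18} (1998), 293--301.

\bibitem{FW} F. Faure \& T. Weich, \textit{Global normal form and asymptotic spectral gap for open partially expanding maps}, Comm. Math. Phys. {\bf 356} (2017), 755--822.

\bibitem{Go} L. Gossart, \textit{Flat traces for a random partially expanding map}, arXiv:1902.00270.

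\bibitem{Gu} L. Guth, \textit{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. {\bf 158} (2015), 147--153.

\bibitem{He} H. Hennion, \textit{Sur un th\'eor\`eme spectral et son application aux noyaux lipschitziens}, Proc. Amer. Math. Soc. {\bf 118} (1993), 627--634.

\bibitem{HSY} B. R. Hunt, T. Sauer \& J. A. Yorke, \textit{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. {\bf 27} (1992), 217--238.

\bibitem{Mo} J. Moy, \textit{Spectral gap for Pollicott-Ruelle resonances on random coverings of Anosov surfaces}, arXiv:2602.03726.

\bibitem{N} F. Naud, \textit{On the rate of mixing of circle extensions of Anosov maps}, J. Spectr. Theory {\bf 9} (2019), 791--824.

\bibitem{PP} W. Parry \& M. Pollicott, \textit{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque {\bf 187--188} (1990).

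\bibitem{Po} M. Pollicott, \textit{On the mixing of Axiom A attracting flows and a conjecture of Ruelle}, Ergodic Theory Dynam. Systems {\bf 19} (1999), 535--548.

\bibitem{T1} M. Tsujii, \textit{Decay of correlations in suspension semi-flows of angle-multiplying maps}, Ergodic Theory Dynam. Systems {\bf 28} (2008), 291--317; arXiv:math/0511338.

\bibitem{T2} M. Tsujii, \textit{The error term of the prime orbit theorem for expanding semiflows}, Ergodic Theory Dynam. Systems {\bf 38} (2018), 1954--2000; arXiv:1502.00422.

\end{thebibliography}

\end{document}
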